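\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newcommand{\tr}{^{\top}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Skew Hadamard matrices and a fixed power of two]{Skew Hadamard matrices of all orders divisible by a fixed power of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An array filled with commuting blocks turns the orthogonality conditions of a Hadamard matrix into a single equation. We construct such arrays of \emph{skew} type for any number of blocks, and we solve the resulting equation with a \emph{bounded} number of blocks. It follows that there is an absolute constant $c$ such that every positive multiple of $2^c$ is the order of a skew Hadamard matrix. This proves a conjecture of Seberry from 1978, with an exponent independent of the odd part of the order. As an application we obtain doubly regular tournaments of all orders in an arithmetic progression.
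\end{abstract}
\maketitle
{\bf 2020 Mathematics Subject Classification.} Primary 05B20, secondary 05C20, 11P55.

\section{Introduction}

A Hadamard matrix of order $n$ is a $\pm1$ matrix $H$ with $HH\tr=nI$. It is \emph{skew} if $H=I+S$ with $S\tr=-S$, and then $S$ is called a \emph{skew conference matrix}. Skew Hadamard matrices are expected to exist whenever $4$ divides $n$, and infinite families go back to Paley \cite{Pa} and Williamson \cite{Wi}. A weaker question is which power of $2$ suffices for a given odd number $q$. Without the skewness condition, Seberry Wallis \cite{SW} showed that $2^tq$ is a Hadamard order once $t$ exceeds about $2\log_2q$. Craigen \cite{Cr} lowered the constant by means of signed groups and Golay sequences; see \cite{DJ} and \cite{AF} for later work on this unrestricted problem. In 1978 Seberry \cite{Se} conjectured that for every odd $q$ there is also a \emph{skew} Hadamard matrix of some order $2^tq$. The recent paper \cite{SS} lists this as its Problem 2. It records that the symmetric analogue is true, and that Kline, following Seberry's method, has settled the skew case for $q=509203$ and for the prime powers $q\equiv3,5\pmod 8$ and $q\equiv7\pmod{16}$. We prove the conjecture for all $q$, and show that \emph{one and the same $t$ works for every $q$}.

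Commuting blocks are used in Sz\"oll\H{o}si's construction \cite{Sz} of complex Hadamard matrices of the form $\left[\begin{smallmatrix}A&B\\B^*&-A^*\end{smallmatrix}\right]$. His blocks are circulant, hence they commute, and only the condition that $AA^*+BB^*$ be scalar remains. He meets it by letting one block produce an error $\alpha$ and the other one $-\alpha$. Like him, we first reduce the skew problem to one equation for commuting blocks. Then we use two kinds of components made of circulants: one has a surplus along a thin band, and the other has a hole of the same shape. A cancellation of this sort, with a matching in place of the band, is present in the work of Miyamoto \cite{Mi}.

In section $2$ we construct the array, starting from five matrices of order $8$. In section $3$ we build the components, which requires some analytic number theory. In section $4$ we cancel the surplus against the holes and obtain the main result, Theorem \ref{main}. The last section contains an application to tournaments. The words ``bounded'' and $O(\cdot)$ refer to absolute constants unless stated otherwise.

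\section{The array}

Let $A$ be a matrix indexed by a finite set $\Omega$, with entries $0,\pm1$ and zero diagonal. Its \emph{graph} consists of the pairs $\{u,v\}$ for which $A_{uv}$ or $A_{vu}$ is nonzero. We call $A$ a \emph{block} if it is skew-symmetric, or symmetric with a bipartite graph, or \emph{oriented}, meaning that $A_{uv}A_{vu}=0$ for all $u,v$. Put $\varphi[A]=AA\tr$ in the first two cases and $\varphi[A]=AA\tr+A\tr A$ in the third. A finite family of blocks is \emph{balanced of weight $w$} if its members and their transposes all commute, and
\begin{equation}\label{bal}
\sum_A\varphi[A]=wI.
\end{equation}
The diagonal of \eqref{bal} shows that $w$ is the total degree of the graphs at each vertex. Our aim is to turn balanced families into skew Hadamard matrices.

We write $\Pi_v$ for the permutation matrix of the translation by $v\in\F_2^r$. These matrices are symmetric and commute. We also use the pairwise anticommuting matrices
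\[
\sP=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad
\sQ=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad
\sR=\begin{bmatrix}0&1\\-1&0\end{bmatrix}.
\]

\begin{lemma}\label{eight}
There are real matrices $s,g,x,y,U$ of order $8$ with the following properties.

a) $s$ is a skew conference matrix, $g$ is a symmetric Hadamard matrix, and $x,y$ are skew-symmetric with $xx\tr=yy\tr=8I$.

b) Each of $g,x,y$ anticommutes with $s$, the matrix $g$ commutes with $x$ and $y$, and $xy=-yx$.

c) $U$ is orthogonal, $Us=sU$, $Ug=-gU$, and $Ug,Ux,Uy$ are $\pm1$ matrices.
\end{lemma}
\begin{proof}
Consider the skew-symmetric signed permutation matrices
\begin{gather*}
E_1=I\otimes\sQ\otimes\sR,\quad E_2=I\otimes\sP\otimes\sR,\quad
E_3=\sQ\otimes\sR\otimes I,\quad E_4=\sP\otimes\sR\otimes I,\\
E_5=\sR\otimes I\otimes\sQ,\quad E_6=\sR\otimes I\otimes\sP,\quad E_7=\sR\otimes\sR\otimes\sR.
\end{gather*}
Any two have anticommuting factors in exactly one place. Hence the matrices $E(\xi)=\sum\xi_jE_j$ satisfy
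\begin{equation}\label{cl}
E(\xi)E(\zeta)+E(\zeta)E(\xi)=-2\langle\xi,\zeta\rangle I.
\end{equation}
Put $a_i=E_{2i-1}-E_{2i}$ for $i=1,2,3$, put $b=(E_1-E_3)(E_2-E_4)$, and define
\[
s=E_1+\dots+E_7,\quad g=a_1a_2a_3,\quad x=2a_1,\quad y=2a_2,\quad U=\tfrac14\,ba_1a_2.
\]
The support of $E_j$ is that of $\Pi_{v_j}$, where
\[
(v_1,\dots,v_7)=(001,011,010,110,100,101,111).
\]
A product of three differences $E_i-E_j$ is a $\pm1$ matrix whenever the three vectors $v_i+v_j$ are independent, because its eight terms then have disjoint supports. These vectors are $010,100,001$ for $a_1,a_2,a_3$, and $011,101$ for the factors of $b$. Thus $g,ba_1,ba_2,ba_3$ are $\pm1$ matrices.

By \eqref{cl} the matrices $s,a_1,a_2,a_3$ anticommute in pairs, $s^2=-7I$ and $a_i^2=-2I$. This gives a) and b). Again by \eqref{cl}, conjugation by $E_i-E_j$ acts on $E_1,\dots,E_7$ as the negative of the transposition $(ij)$. So conjugation by $b$ swaps $a_1,a_2$ and fixes $a_3,s$, while $a_1a_2$ commutes with $s$ and $g$. Finally, $U$ is a product of four orthogonal matrices $(E_i-E_j)/\sqrt2$, and $Ug=-ba_3$, $Ux=ba_2$, $Uy=-ba_1$.
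\end{proof}

A skew-symmetric matrix cannot have all entries $\pm1$. Part c) says that $x$ and $y$ acquire such entries when their rows and columns are written in different bases. To use this, let $S$ be a skew conference matrix of order $M$, let $\chi_1,\dots,\chi_\lambda:\Omega\to\{0,1\}$ be any functions, and put $W=8^\lambda M$ and
\begin{gather*}
\Theta=\bigoplus_{u\in\Omega}U^{\chi_1(u)}\otimes\dots\otimes U^{\chi_\lambda(u)}\otimes I_M,\\
S_0=\sum_{i=1}^{\lambda}g^{\otimes(i-1)}\otimes s\otimes I_{8^{\lambda-i}M}+g^{\otimes\lambda}\otimes S,
\qquad \hat S=\Theta(I_\Omega\otimes S_0)\Theta\tr.
\end{gather*}
A \emph{word} is a product $w=w_1\otimes\dots\otimes w_\lambda$ with letters $w_i\in\{g,x,y\}$. For $A$ indexed by $\Omega$ and $Y$ of order $M$ write
\[
[A,w,Y]=\Theta(A\otimes w\otimes Y)\Theta\tr.
\]
We regard these matrices as $\Omega\times\Omega$ arrays of \emph{cells} of order $W$.

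\begin{lemma}\label{twist}
a) The diagonal cells of $\hat S$ are skew conference matrices, and its other cells vanish.

b) If $YS=-SY$, then $[A,w,Y]$ anticommutes with $\hat S$.

c) Let $Y$ be a $\pm1$ matrix, and suppose that $\chi_i(u)\ne\chi_i(v)$ whenever $A_{uv}\neq0$ and $w_i\ne g$. Then the cell $(u,v)$ of $[A,w,Y]$ is $A_{uv}$ times a $\pm1$ matrix.
\end{lemma}
\begin{proof}
The terms of $S_0$ are skew-symmetric and anticommute in pairs. The $i$th term has entries $\pm1$ at those pairs of indices whose last differing coordinate is the $i$th one, and it vanishes elsewhere. The squares of the terms add up to $-(W-1)I$. Conjugation by a cell of $\Theta$ only changes signs of terms, so a) follows. Every letter commutes with $g$ and anticommutes with $s$, which gives b). In c), each factor $U^{\chi_i(u)}w_iU^{-\chi_i(v)}$ of a nonzero cell is $\pm g$, $Uw_i$ or $\pm(Uw_i)\tr$.
\end{proof}

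\begin{lemma}\label{gamma}
For every $n$ there are a skew conference matrix $S$ and symmetric Hadamard matrices $\Gamma_1,\dots,\Gamma_n$, of a common order which is a power of $2$, such that these $n+1$ matrices anticommute in pairs.
\end{lemma}
\begin{proof}
We apply Lemma \ref{twist} to the conference matrix $\sR$, with $\Omega=\F_2^r$ and $2^r\ge n$. For each $v\ne0$ we form two words $w_v^+,w_v^-$, as follows.

For each unordered pair of distinct words, belonging to $v$ and $v'$ say, we reserve one position $i$, and let $\chi_i$ be a linear form with $\chi_i(v)=\chi_i(v')=1$. Here one of the two words gets the letter $x$, the other gets $y$, and all remaining words get $g$. For each word $w_v^\pm$ we reserve one more position, with a linear form taking the value $1$ at $v$. Here all other words get $g$, and $w_v^\pm$ gets $g$ or $x$, so that $w_v^+$ is symmetric and $w_v^-$ is skew-symmetric. Any two of these words anticommute. Put
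\[
N_v^\pm=[\Pi_v,w_v^\pm,\sP-\sQ]\quad(v\neq0),\qquad N_0^+=[I,g^{\otimes\lambda},\sP+\sQ].
\]
Since $\sR,\sP+\sQ,\sP-\sQ$ anticommute in pairs, these matrices anticommute with each other and with $\hat S$. We have $(N_v^\pm)\tr=\pm N_v^\pm$ and $(N_v^\pm)^2=\pm WI$. By Lemma \ref{twist}, $N_v^\pm$ has entries $\pm1$ in the cells $(u,u+v)$ and vanishes elsewhere. Therefore $\hat S+\sum_{v\ne0}N_v^-$ and the $2^r$ matrices $\sum_v(-1)^{u\cdot v}N_v^+$, $u\in\Omega$, have the required properties.
\end{proof}

We can now write down the array.

\begin{proposition}\label{array}
Suppose that the graphs of a balanced family of $n$ blocks partition the complete graph on $\Omega$. Then there is a skew Hadamard matrix of order $2^t|\Omega|$, where $t$ is bounded in terms of $n$.
\end{proposition}
\begin{proof}
We first remove the oriented blocks by doubling $\Omega$. Replace an oriented $A$ by $(A-A\tr)\otimes I_2$ and $(A+A\tr)\otimes\sP$, replace any other $A$ by $A\otimes I_2$ and $A\otimes\sP$, and add $I\otimes\sP$. Each replacement doubles the contribution to \eqref{bal}, so the hypothesis is preserved.

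Let then $A_1,\dots,A_n$ be skew-symmetric or symmetric, and take $S,\Gamma_1,\dots,\Gamma_n$ from Lemma \ref{gamma}. We use words of length $n$. If $A_i$ is skew-symmetric, let $\chi_i=0$ and $w^{(i)}=g^{\otimes n}$. Otherwise let $\chi_i$ be a bipartition of its graph, and let $w^{(i)}$ have $x$ in position $i$ and $g$ elsewhere. These words commute, so the terms of
\[
C=\hat S+\sum_{i=1}^n[A_i,w^{(i)},\Gamma_i]
\]
are skew-symmetric and anticommute in pairs. By \eqref{bal} we get $CC\tr=\bigl(W-1+W(|\Omega|-1)\bigr)I$. By Lemma \ref{twist} the off-diagonal entries of $C$ are $\pm1$.
\end{proof}

It will be easier to cover the complete graph several times, by families which do not commute with one another. This is enough, because such families can be separated by mutually orthogonal $\pm1$ matrices of rank one, a device used by Kharaghani \cite{Kh}.

\begin{proposition}\label{multi}
Let $k$ be a power of $2$. Suppose that we are given $k$ balanced families of weight $|V|-1$ on a set $V$, and a partition of $V$ into classes called \emph{types}. Suppose that for any types $\alpha,\beta$ the blocks of all the families can be coloured with $k$ colours, so that each pair $\{u,v\}$ with $u\in\alpha$, $v\in\beta$, $u\ne v$ lies in the graph of exactly one block of each colour. Suppose also that a single colouring serves for all cases $\alpha=\beta$. Then there is a skew Hadamard matrix of order $2^t|V|$, where $t$ is bounded in terms of $k$ and the numbers of blocks and types.
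\end{proposition}
\begin{proof}
Index both the families and the colours by an $\F_2$-vector space $F$ of size $k$. Order the types. Let $\kappa_0$ be the colouring for equal types, and $\kappa_e$ the colouring for a pair $e$ of distinct types. Let $\mathbf F$ be the space of vectors $c$ with coordinates $c_0$ and $c_e,c_e'$ in $F$, where $e$ runs over these pairs, and let $\mathbf F_0=\{c:c_0=0\}$.

For a type $\alpha$ define a linear map $L_\alpha:\mathbf F_0\to\mathbf F$ by
\[
(L_\alpha\omega)_0=\sum_{\max e=\alpha}\omega_e',\qquad
(L_\alpha\omega)'_e=\omega_e\ \text{ if }\min e=\alpha,
\]
all other coordinates being zero. The map $\omega\mapsto\omega+L_\alpha\omega+L_\beta\omega$ is injective. Its image is $\mathbf F_0$ if $\alpha=\beta$, and otherwise it is the kernel of
\[
c\mapsto c_0+c_{\{\alpha,\beta\}}+\sum_{\max e\in\{\alpha,\beta\}}c_e'.
\]
For a block $A$ define $c(A)\in\mathbf F$ by $c_0=\kappa_0(A)$, $c_e=\kappa_0(A)+\kappa_e(A)$ and $c_e'=0$. The coset of the above image which contains $c(A)$ is then given by the colour of $A$ for $\alpha,\beta$. Hence, for distinct $u\in\alpha$ and $v\in\beta$, the vector
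\begin{equation}\label{col}
c(A)+\omega+L_\alpha\omega+L_\beta\omega
\end{equation}
takes every value in $\mathbf F$ exactly once, as $\omega$ runs over $\mathbf F_0$ and $A$ runs over the blocks whose graph contains $\{u,v\}$.

Label the characters of $\mathbf F$, viewed as $\pm1$ column vectors, as $h_{f,\omega}$ with $f\in F$, $\omega\in\mathbf F_0$. Put $\Delta_\omega=\bigoplus_{u\in V}\Pi_{L_{\alpha(u)}\omega}$, where $\alpha(u)$ is the type of $u$. On $V\times\mathbf F\times\mathbf F$ take the blocks
\[
\bigl(\Delta_\omega(A\otimes\Pi_{c(A)+\omega})\Delta_\omega\bigr)\otimes h_{f,\omega}h_{f,\omega}\tr
\qquad(A\text{ in family }f,\ \omega\in\mathbf F_0),
\]
each of the same kind as $A$, and the matchings $I\otimes\Pi_c\otimes\Pi_d$ with $(c,d)\ne(0,0)$. By \eqref{col} their graphs partition the complete graph. Blocks with different labels $(f,\omega)$ have zero product, those with the same label commute, and the matchings commute with everything. The same holds for the transposes. Since $\sum(hh\tr)^2=|\mathbf F|^2I$, the new family is balanced, and Proposition \ref{array} applies.
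\end{proof}

\section{Circulant blocks of arbitrary length}

In this section we fill long intervals of a cyclic group with a bounded number of commuting blocks. The price is an auxiliary factor in the order. It is essential that this factor be small, and that it contain only a bounded power of $2$.

For a matrix of real Laurent polynomials put $F^*(z)=F(1/z)\tr$. We shall use the following known results. The first comes from placing Golay pairs of $2$-power length side by side, with a monomial for the units digit.

\begin{fact}[\cite{Go}]\label{golay}
If $\ell$ has $w$ nonzero binary digits, then there are at most $2w$ polynomials $f_i$ with coefficients $0,\pm1$, whose supports partition $\{0,\dots,\ell-1\}$, such that $\sum f_if_i^*=\ell$.
\end{fact}
\begin{fact}[\cite{Pa}, \cite{Wi}]\label{will}
Every product of a power of $2$ and numbers $p+1$, where the $p\equiv3\pmod4$ are primes, not necessarily distinct, is the order of a skew Hadamard matrix.
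\end{fact}
\begin{fact}[\cite{Wil}]\label{mols}
For large $m$ there are at least $m^{1/17}-2$ mutually orthogonal Latin squares of order $m$.
\end{fact}
\begin{fact}[\cite{Ay}]\label{three}
Every large integer congruent to $1$ modulo $8$ is a sum of three primes congruent to $3$ modulo $8$.
\end{fact}
\begin{fact}[\cite{GK}]\label{gk}
For every $\varepsilon>0$ there are $n_1,n_2$ with the following property. If $r$ is prime, $A\subseteq\F_r$ and $|A|>r^\varepsilon$, then every element of $\F_r$ is a sum of $n_1$ products of $n_2$ elements of $A$.
\end{fact}
The last one is the fundamental lemma of the sieve combined with the Bombieri--Vinogradov theorem, see \cite[Chapters 6 and 17]{IK}.
\begin{fact}\label{sieve}
There is an absolute constant $0<\eta<1$ such that the following holds for large $Y$. If one residue class is chosen modulo each odd prime $r\le Y^\eta$, then at least $\eta Y/\log^2Y$ primes $p\equiv3\pmod8$ in $(Y,2Y]$ avoid all the chosen classes.
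\end{fact}

From now on $N$ is a sufficiently large integer, $L=\log N$ and $\omega=\lceil217/\eta\rceil$. We consider numbers
\begin{equation}\label{m}
m=p+1,\qquad p\equiv3\ (\mathrm{mod}\ 8)\text{ prime},\qquad L^{4\omega+8}<p\le2L^{4\omega+8}.
\end{equation}

A \emph{Hadamard polynomial} of order $n$ and length $\ell$ is a polynomial $F=\sum_{0\le\tau<\ell}F_\tau z^\tau$ with $FF^*=n\ell I$, whose coefficients are $\pm1$ matrices of order $n$. These are the mutually orthogonal complementary sets of \cite{TL}. Given $F$, put
\begin{equation}\label{single}
\tilde F=\mathrm{Diag}(1,z,\dots,z^{n-1})\,F(z^{n^2})\,\mathrm{Diag}(1,z^n,\dots,z^{n(n-1)}).
\end{equation}
Then $\tilde F\tilde F^*=n\ell I$, and each of the $n^2\ell$ coefficients of $\tilde F$ has a single nonzero entry, which is $\pm1$.

Call $\ell$ \emph{admissible} if there is a Hadamard polynomial of order $2m^2$ and length $\ell$. Let $\mathcal X$ be the multiplicative monoid generated by $2$ and the numbers $2(p+1)$, where $p\equiv3\pmod8$ is prime and $p+1\le m^{1/3}$.

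\begin{lemma}\label{short}
For every $\ell\in\mathcal X$ there are Hadamard polynomials of length $\ell$ and of orders $m^2$ and $2m^2$.
\end{lemma}
\begin{proof}
Call $M=\sum_{0\le\tau<\ell}M_\tau z^\tau$ \emph{thin} of length $\ell$ if $MM^*=\ell I$ and each row of each $M_\tau$ has exactly one nonzero entry, equal to $\pm1$. Direct sums of thin polynomials of equal length are thin. If $M,M'$ are thin of the same order and of lengths $\ell,\ell'$, then $M(z)M'(z^\ell)$ is thin of length $\ell\ell'$. Multiplying a thin polynomial on the right by a Hadamard matrix gives a Hadamard polynomial. So it suffices to find a thin polynomial of order $m$ for each generator of $\mathcal X$.

If $H$ is a Hadamard matrix of order $h$, then $H\,\mathrm{Diag}(1,z,\dots,z^{h-1})$ is thin of order and length $h$. This gives length $2$ in all even orders, and then length $2h$ in order $h$, for $h=p+1$.

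We next obtain length $2h$ in an order which is a power of $2$. Take $f_1,\dots,f_n$ from Fact \ref{golay} with $\ell=h/2$, so that $4\le2^{n+1}\le h^2$. Put
\[
X_i=\sQ^{\otimes(i-1)}\otimes\bigl(\sP\otimes I_{2^{n-i}}\otimes I_2+\sR\otimes I_{2^{n-i}}\otimes\sP\bigr).
\]
Then $X_iX_j+X_jX_i=0$ and $X_iX_j\tr+X_j\tr X_i=4\delta_{ij}I$. Hence $A=\sum_i(f_iX_i+z^{h-1}f_i^*X_i\tr)$ satisfies $AA^*=4\sum f_if_i^*\,I=2hI$. Each row of each of its $h$ coefficients has two nonzero entries, in columns differing only in the last coordinate. So $A(z^2)(I\otimes\mathrm{Diag}(1,z))$ is thin of length $2h$.

Finally $\gcd(h,2^{n+1})=4$ divides $m$, and $m\ge h^3$. Thus $m$ is a nonnegative integer combination of $h$ and $2^{n+1}$, and we take a direct sum.
\end{proof}

Large elements of $\mathcal X$ are divisible by large powers of $2$. Mutually unbiased bases give us long \emph{odd} lengths as well.

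\begin{lemma}\label{odd}
If $k\le L$ and $x_1,\dots,x_k\in\mathcal X$, then $\prod_j(1+m^4x_j)$ is admissible.
\end{lemma}
\begin{proof}
We recall a construction of Wocjan and Beth \cite{WB}. By Fact \ref{mols} there are $k+2$ partitions of $m^2$ points into lines of size $m$, such that lines from different partitions meet exactly once. Placing a normalized Hadamard matrix on each line gives orthogonal matrices $B_0,\dots,B_{k+1}$ for which $B_i\tr B_j$ has entries $\pm1/m$ whenever $i\neq j$.

Let $F_j$ be a Hadamard polynomial of order $m^2$ and length $x_j$. Put $\ell_j=1+m^4x_j$ and $A_j=mB_j\tilde F_jB_j\tr$, so that $A_jA_j^*=(\ell_j-1)I$. Then
\[
Y_j=\begin{bmatrix}zA_j&I\\-z^{\ell_j-1}I&z^{\ell_j-2}A_j^*\end{bmatrix}
\]
satisfies $Y_jY_j^*=\ell_jI$. Each of its $\ell_j$ coefficients has exactly one nonzero cell in each of the two rows. This cell is $\pm I$ or $\pm m\,bb'^{\top}$, where $b,b'$ are columns of $B_j$.

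Let $Y=Y_1(z)Y_2(z^{\ell_1})\cdots Y_k(z^{\ell_1\cdots\ell_{k-1}})$. Each coefficient of $Y$ is a single product of coefficients, so it also has one nonzero cell $Z$ in each row. Up to sign, $Z$ is a product of $r\ge0$ matrices $m\,bb'^{\top}$ belonging to distinct bases. The entries of $B_0\tr ZB_{k+1}$ are therefore $\pm m^rm^{-r-1}$. It follows that $m(I_2\otimes B_0\tr)\,Y\,((\sP+\sQ)\otimes B_{k+1})$ is the required Hadamard polynomial.
\end{proof}

We now show that the admissible lengths form an additive basis. The argument is in the spirit of the circle method for smooth numbers, cf.\ \cite{Ha}.

\begin{lemma}\label{basis}
There is an absolute constant $\sigma_0$ such that every integer $0\le n\le N$ is a sum of at most $\sigma_0$ admissible lengths.
\end{lemma}
\begin{proof}
\emph{Step 1: a random factor.} Put $Y=m^{1/4}\ge L^{\omega+2}$. For primes $p_1,\dots,p_{200}\equiv3\pmod8$ in $(Y,2Y]$ consider
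\[
\ell=1+m^4\prod_{i=1}^{200}2(p_i+1)\asymp Y^{216}.
\]
When $p_2,\dots,p_{200}$ are fixed, a given prime divides $\ell$ for at most one residue class of $p_1$. By Fact \ref{sieve}, for at least $(\eta Y/\log^2Y)^{200}$ tuples all prime factors of $\ell$ exceed $Y^\eta$. Such an $\ell$ has at most $\omega$ prime factors, counted with multiplicity. By the pigeonhole principle, at least $Y^{200}/L^2$ of these tuples have $y\le\ell\le y(1+1/L)$, for some $Y^{216}\le y\le Y^{217}$.

Choose one of them uniformly at random. Any given prime divides $\ell$ with probability $O(L^2Y^{-\eta})$. By the divisor bound, $\ell$ takes any given value with probability at most $L^2Y^{-199}$. A product of $j\le L$ independent copies of $\ell$ lies in $[y^j,3y^j]$ and is admissible by Lemma \ref{odd}. Distributing its prime factors among the $j$ copies, we see that it takes any given value with probability at most
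\begin{equation}\label{atom}
j^{j\omega}(L^2Y^{-199})^j\le Y^{-198j}\le y^{-0.9j}.
\end{equation}

\emph{Step 2: small numbers.} By Fact \ref{three}, every nonnegative integer up to $Y$ is a sum of $O(1)$ elements of $\mathcal X$, namely of ones and numbers $2(p+1)$. Expanding in a base $2^e\in(Y/2,Y]$, we get the same for all numbers $2^bd$ with $b\ge0$ and $0\le d\le y^{50}$.

So assume $n>y^{50}$. Choose $k$ with $y^{k+1}\le n<y^{k+2}$, and put $X=y^k$. Let $u$ be a product of $k$ independent copies of $\ell$, and let $f(\alpha)=\mathbb E\,e^{2\pi i\alpha u}$. Define the \emph{height} of $\alpha$ as
\[
Q=\min_{q\ge1}\max(q,X\|q\alpha\|),
\]
where $\|\cdot\|$ is the distance to the nearest integer. By Dirichlet's theorem $Q\le\sqrt X$.

\emph{Step 3: if $Q\ge y^{20}$ then $|f(\alpha)|\le Q^{-\gamma}$, for an absolute constant $\gamma>0$.} Let $q$ attain the minimum. Then $\alpha=a/q+\beta$ with $(a,q)=1$ and $Q=\max(q,qX|\beta|)$. Choose $Z=y^j$ with $Z\le Q<yZ$, so that $2j\le k$ and $Q\le Z^{21/20}$. Write $u=u_1u_2w$, where $u_1,u_2$ consist of $j$ factors each. Then $X/Z^2\le w\le3X/Z^2$.

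As $q$ has $O(L)$ prime divisors, each factor fails to be coprime to $q$ with probability $O(L^3Y^{-\eta})\le Y^{-\eta/2}/k$. Hence more than $j/5$ factors fail with probability at most $Y^{-\eta j/10}\le Z^{-\eta/2170}$. Outside this event $(q,w)\le(2y)^{j/5}\le Z^{1/4}$.

Fix a value of $w$ with $(q,w)\le Z^{1/4}$. Choose coprime $a',q'$ with $1\le q'\le Z^{7/4}$ and $|q'w\alpha-a'|\le Z^{-7/4}$. Suppose that $q'\le Z^{1/4}$. Then
\[
|q'wa/q-a'|\le Z^{-7/4}+q'w|\beta|\le4QZ^{-7/4}/q<1/q,
\]
so $q'wa/q=a'$. This gives $q\mid q'w$, hence $q\le Z^{1/2}$. It also gives $q'w|\beta|\le Z^{-7/4}$, hence $X|\beta|\le Z^{1/4}$. Thus $Q\le Z^{3/4}$, a contradiction.

Therefore $Z^{1/4}<q'\le Z^{7/4}$. By the Cauchy--Schwarz inequality, \eqref{atom} and Vinogradov's estimate for sums of minima \cite[Chapter 13]{IK},
\begin{align*}
\bigl|\mathbb E\,e^{2\pi i\alpha wu_1u_2}\bigr|^2
&\le Z^{-1.8}\sum_{|h|\le3Z}\min\bigl(3Z,\|h\alpha w\|^{-1}\bigr)\\
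&\ll Z^{-1.8}(Z/q'+1)(Z+q'\log q')\ll Z^{-1/20}\log Z.
\end{align*}
Averaging over $w$ proves the claim.

\emph{Step 4: the representation.} Choose powers of two with $X/(2y^{20})<2^b\le X/y^{20}$ and $y^{20}\le2^{b_0}<2y^{20}$. Let $d$ be uniform on $\{0,\dots,2^{b_0}-1\}$, and let $\Sigma$ be a sum of $s=\lceil3/\gamma\rceil$ copies of $u$, all these variables being independent. We estimate the Fourier coefficients of $d+\Sigma$ at the nonzero points $\alpha\in2^{-b}\Z/\Z$.

If the height of $\alpha$ is below $y^{20}$, then $\|q\alpha\|<2^{-b}$ for some $q<y^{20}$. So $q\alpha$ is an integer, the denominator of $\alpha$ divides $2^{b_0}$, and the factor coming from $d$ vanishes. Further, at most $\sum_{q\le Q}q(1+2Q/q)\le3Q^2$ of our points have height at most $Q$. By Step 3 the absolute values of the remaining coefficients add up to at most $\sum_{i\ge0}3(2^{i+1}y^{20})^2(2^iy^{20})^{-3}<1$.

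Consequently $d+\Sigma\equiv n\pmod{2^b}$ with positive probability. For such an outcome $n=d+\Sigma+2^bd'$, where $0\le d'\le2y^{22}$ because $yX\le n<y^2X$. Step 2 deals with $d$ and $2^bd'$.
\end{proof}

The polynomials belonging to different summands will be put on different tensor factors. The next lemma allows us to fill the unused factors without losing commutativity.

\begin{lemma}\label{comm}
There is a symmetric Hadamard matrix $G_0$ of order $16m^4$ such that, for each admissible $\ell$, some Hadamard polynomial of order $16m^4$ and length $32m^6\ell$ commutes with $G_0$.
\end{lemma}
\begin{proof}
Put $n=2m^2$, and let $r_1,\dots,r_{2n}$ be the columns of a Hadamard matrix of order $2n$. Let $\Lambda_1,\dots,\Lambda_{2n}$ be the identity and the matchings in a $1$-factorization of the complete graph on $2n$ vertices. As in \cite{Kh}, $G_0=\sum\Lambda_i\otimes r_ir_i\tr$ is a symmetric Hadamard matrix.

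After reordering coordinates, $\Lambda_i$ has the eigenvectors $v=(h,\pm h)$, where $h$ runs over the columns of a Hadamard matrix of order $n$. The vectors $v\otimes r_i$ are eigenvectors of $G_0$. They form the columns of a Hadamard matrix $B$, and we arrange them in $4n$ groups of size $n$, each with a common eigenvalue. If $F$ has order $n$ and length $\ell$, then by \eqref{single} the polynomial $B\bigl(\bigoplus_{0\le t<4n}z^{tn^2\ell}\tilde F\bigr)B\tr$ is as required.
\end{proof}

Remainders modulo powers of $m$ will be handled by Fact \ref{golay}. For this we have to choose $m$ with some care.

\begin{lemma}\label{moduli}
There are $m,m'$ as in \eqref{m}, not divisible by $3$ and with $\gcd(m,m')=4$, such that the following holds for each fixed $e$. Every residue class modulo $(mm')^e$ contains a positive integer of size $N^{o(1)}$ with $O_e(1)$ nonzero binary digits.
\end{lemma}
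\begin{proof}
Put $Y=L^{4\omega+8}$. By Fact \ref{sieve} there are at least $\eta Y/\log^2Y$ choices of $m$ all of whose odd prime factors exceed $Y^\eta$. Each of them has $O(1)$ prime factors, counted with multiplicity. Forbidding $O(L)$ further odd primes removes only $O(LY^{1-\eta})$ choices. So we can take $m$ and $m'$ coprime to $\prod_{1\le i\le\sqrt L}(2^i-1)$, and with no common odd factor.

Call an integer \emph{cheap} if it is a nonempty sum of $O_e(1)$ powers $2^i$ with $i=O_e(\sqrt L)$. Sums and products of boundedly many cheap integers are cheap. Call $d$ \emph{good} if every class modulo $d$ contains a cheap integer. Clearly $2$ is good. An odd prime $r\mid mm'$ is good by Fact \ref{gk}, since $r\le Y$ and the powers $2^i$ with $0\le i\le\sqrt L$ are distinct modulo $r$. As $(mm')^e$ has $O_e(1)$ prime factors, it remains to show that $dr$ is good whenever $d$ and the prime $r$ are.

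If $u\equiv-1\pmod d$ and $v\equiv-1\pmod r$ are cheap, then so is $u+v+uv\equiv-1\pmod{dr}$. Hence modulo $dr$ we may also subtract. Choose cheap representatives $s_x$ of the classes $x\in\Z_d$. The $d$ numbers $s_{x+1}-s_x-1$ are multiples of $d$ with sum $-d$, so one of them, say $\theta$, is not divisible by $dr$. The numbers $s_x+\theta t$, where $t$ runs over cheap representatives modulo $r$, meet every class modulo $dr$.
\end{proof}

Fix such $m,m'$, and put $\sigma=10\sigma_0$, $K=(16m^4)^\sigma$ and $K'=(16m'^4)^\sigma$. Both $K$ and $K'$ are of size $N^{o(1)}$.

Let $\delta=N^{o(1)}$ be a positive even integer with $O(1)$ nonzero binary digits. A \emph{band of length $T$} is a bipartite graph whose two sides, the \emph{rows} and the \emph{columns}, are copies of $\Z_T$, and in which row $x$ is joined to the columns $x,x+1,\dots,x+\delta-1$.

Let $N^{2/3}\le T\le N$, and let $\B$ be a disjoint union of $K^2$ bands of length $T$. By a \emph{layer} we mean one of the following four graphs on its vertices: the union of the complete graphs on the two sides, the complete bipartite graph between the sides, the graph $\B$, or its bipartite complement $\overline\B$.

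\begin{proposition}\label{comp}
Take a list of at most $10$ layers, with repetitions allowed, whose degrees add up to $w$. Then there are two balanced families of weight $w$, with $O(1)$ blocks in all, whose blocks can be sorted into two groups for each layer of the list, so that the graphs in each group partition that layer. The same holds with $K'$ in place of $K$.
\end{proposition}
\begin{proof}
Identify the vertices with $\Z_{2T}\times\{1,\dots,K\}^2$. We do this so that the sides are given by the parity of the first coordinate, and $\B$ joins $(x,i,j)$ to $(x+\tau,i,j)$ for odd $\tau$ with $|\tau|<\delta$. At a given offset $0\le\tau\le T$, a layer joins the last two coordinates by one of the patterns $0$, $I$, $J-I$, $J$, where $J$ is the all-ones matrix of order $K^2$.

Let $z$ be the cyclic shift of $\Z_{2T}$, let $G=G_0^{\otimes\sigma}$, and let $C$ be a skew conference matrix of order $K$, given by Fact \ref{will}. Take the $f_i$ from Fact \ref{golay} with $\ell=\delta/2$. For each layer we put the following blocks into the first family.

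(i) The pattern $I$ occurs only in $\B$, at the odd offsets below $\delta$. We take $zf_i(z^2)\otimes I\otimes I$.

(ii) The pattern $J-I$ occurs at the same offsets in $\overline\B$, and at offset $0$ in the first kind of layer. We take $\psi\otimes G\otimes C$ and $\psi\otimes I\otimes C$, where $\psi=zf_i(z^2)$ or $\psi=1$, respectively.

(iii) If $J$ occurs at offset $T$, we take $z^T\otimes G\otimes I$ and $z^T\otimes G\otimes C$.

(iv) The offsets $0<\tau<T$ with pattern $J$, if any, form a progression of difference $2$ with more than $\sqrt N$ terms. By Lemmas \ref{moduli} and \ref{basis} the number of terms is $\ell_0+32m^6(\ell_1+\dots+\ell_j)$, where $\ell_0$ has $O(1)$ nonzero binary digits, $j\le\sigma_0$, and $\ell_1,\dots,\ell_j$ are admissible. Cut the progression accordingly, and let $\tau$ denote the first offset of a piece. For the first piece we take the blocks $z^\tau f(z^2)\otimes G\otimes(I+C)$, with $f$ running over the polynomials of Fact \ref{golay} for $\ell_0$. For each other piece we take $z^\tau F(z^2)\otimes(I+C)$, where $F$ arises from $G$ by replacing one factor $G_0$ with the polynomial of Lemma \ref{comm}. Since $\sigma=10\sigma_0$, we can use a different factor every time, over all the layers.

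The blocks at offsets $0$ and $T$ are skew-symmetric, except for $z^T\otimes G\otimes I$, which is symmetric and bipartite. All the others are oriented. They and their transposes commute, by Lemma \ref{comm}. The sum of $\varphi$ over each set of blocks coming from Fact \ref{golay} is scalar, and $\varphi$ is scalar on each remaining block. So the family is balanced.

The second family is the mirror image of the first under the exchange of the last two coordinates. The supports of $G\otimes C$ and $C\otimes I$ partition the pattern $J-I$. Hence the blocks chosen for a layer partition it, once those of the form $\psi\otimes I\otimes C$ are replaced by their mirror images. This is the first group, and its mirror image is the second. All the graphs are regular, so both families have weight $w$.
\end{proof}

\section{Cancelling the surplus against the holes}

The exact power of $2$ dividing $K^2$, and also $K'^2$, is $2^{24\sigma}$. Assume that $2^{24\sigma+3}$ divides $N$, and let $n\in\{4,8\}$. By Lemma \ref{moduli} we can choose $\delta$ as above, divisible by $2^{24\sigma+3}$, so that the odd part of $K^2$ divides $N-2\delta$ and the odd part of $K'^2$ divides $N+(n-2)\delta$. Then
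\[
N=na+2\delta,\qquad a=K^2T,\qquad a+\delta=K'^2T'
\]
with integers $T,T'$ of size $N^{1-o(1)}$. We use two lists of layers.

A \emph{small component} has sides of size $a$. It consists of the complete graphs on the sides, $n-1$ copies of the complete bipartite graph, and two copies of a union $\B$ of $K^2$ bands of length $T$.

A \emph{large component} has sides of size $a+\delta$. It consists of the complete graphs on the sides, one complete bipartite graph, and $n-2$ copies of $\overline{\B'}$, where $\B'$ is a union of $K'^2$ bands of length $T'$.

Proposition \ref{comp} applies to both, and both have total degree
\[
na-1+2\delta=n(a+\delta)-1-(n-2)\delta=N-1.
\]
We wish to fill the holes $\B'$ with the surplus $\B$. These graphs are not isomorphic, but two copies of each can be made to agree almost exactly.

A \emph{segment} is a sequence of $\delta$ consecutive rows or columns. Take rows and columns indexed by $\Z_a$, and let $R_1,C_1$ be the row and column segments starting at $\delta$. Let $R_*,C_*$ be sequences of $\delta$ additional rows and $\delta$ additional columns.

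\begin{lemma}\label{quartet}
There are graphs $\B_1,\B_2$ on the original rows and columns, each a disjoint union of $K^2$ bands of length $T$, and graphs $\B_1',\B_2'$ on the enlarged sets, each a disjoint union of $K'^2$ bands of length $T'$, with the following properties. Here $X$ and $X'$ are certain sets of original rows and columns, disjoint from $R_1$ and $C_1$.

a) On $X\times X'$ we have $\B_1=\B_2'$ and $\B_2=\B_1'$.

b) On $R_1\times C_1$ the graphs $\B_1,\B_2$ are complementary, and $\B_1',\B_2'$ are empty.

c) On each of $R_*\times C_1$, $R_*\times C_*$ and $R_1\times C_*$ the graphs $\B_1',\B_2'$ are complementary, and $\B_1,\B_2$ are empty.

d) Everywhere else $\B_1=\B_1'$ and $\B_2=\B_2'$.
\end{lemma}
\begin{proof}
For segments $R=(r_i)$ and $C=(c_j)$, let $C\to R$ be the set of edges $r_ic_j$ with $j\ge i$, and let $R\to C$ be the set of those with $j<i$. These two triangles are complementary in $R\times C$. In a band, the edges at the row segment $R$ starting at $x$ form a \emph{left triangle} $C^-\to R$ and a \emph{right triangle} $R\to C^+$, where $C^-$ and $C^+$ start at $x$ and $x+\delta$.

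The band on $\Z_a$, which we call short, contains the chain
\[
C_0\to R_0\to C_1\to R_1\to C_2,
\]
where a segment with index $i$ starts at $i\delta$. Replacing $C_1\to R_1$ by $C_1\to R_*\to C_*\to R_1$ gives the long band, of length $a+\delta$. In either band we may \emph{reverse} the order of the segments strictly between $C_0$ and $C_2$. This only relabels vertices.

A \emph{ladder} in a band of length $\nu\ell$ consists of the $\nu-1$ pairs of row segments starting at $x_0-\lfloor j\ell/2\rfloor$ and $x_0+\lceil j\ell/2\rceil$, for $1\le j<\nu$. Suppose that the two segments of every pair exchange their left neighbours $C^-$. The band is then cut at these nested pairs of places and rejoined crosswise, and it falls into $\nu$ bands of length $\ell$. Exchanging the neighbours on both sides only swaps the labels of paired segments. Hence exchanging just the right neighbours also gives $\nu$ bands of length $\ell$.

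Take a first ladder in the short band with $(\nu,\ell)=(K^2,T)$, and a second one in the long band with $(\nu,\ell)=(K'^2,T')$. We want all their segments to be at distance at least $10\delta$ from each other and from the chain between $C_0$ and $C_2$. This excludes only $O(K^2K'^2\delta)=N^{o(1)}$ values of $x_0$ at each of the two choices, so it can be arranged. The segments of both ladders then lie in both bands. Define the four graphs by the following exchanges.
\[
\begin{array}{c|c|c|c}
&\text{band}&\text{first ladder}&\text{second ladder}\\\hline
\B_1&\text{short}&\text{left}&\text{none}\\
\B_2&\text{short, reversed}&\text{right}&\text{both}\\
\B_1'&\text{long}&\text{none}&\text{left}\\
\B_2'&\text{long, reversed}&\text{both}&\text{right}
\end{array}
\]
Let $X$ be the union of the segments of both ladders, and $X'$ the union of their left neighbours. The edges in $X\times X'$ are exactly the left triangles of the ladders, so a) can be read from the table. Their right triangles are exchanged precisely in $\B_2$ and $\B_2'$, in agreement with d). The only other differences between $\B_i$ and $\B_i'$ lie in the four squares of b) and c). There the reversal turns each triangle into its complement.
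\end{proof}

We call $\B_1,\B_2,\overline{\B_1'},\overline{\B_2'}$ a \emph{quartet}. By the lemma, their sum as a multigraph is twice the complete bipartite graph on the enlarged sets, plus
\begin{equation}\label{err}
R_1\times C_1-R_*\times C_1-R_*\times C_*-R_1\times C_*.
\end{equation}

Now let $|V|=N$. A \emph{structure} is a collection of small and large components whose vertex sets partition $V$. Its layers have $\binom N2$ edges in total. Extending the blocks of Proposition \ref{comp} by zero, we get from each structure two balanced families of weight $N-1$ on $V$.

\begin{lemma}\label{cover}
There is a list of $k_n=2n(n-1)\cdot4n(4n-1)$ structures whose layers cover every pair of vertices exactly $k_n$ times, and whose layers of the kinds $\B$ and $\overline{\B'}$ can be partitioned into quartets.
\end{lemma}
\begin{proof}
Split $V$ into two sequences $D,D'$ of length $\delta$ and copies $V_i$ of $\Z_a$, where $i$ runs over an $\F_2$-vector space of size $n$. For each pair of these copies, decide once which of them gives the rows and which the columns. We use Lemma \ref{quartet} for this pair, with the same ladders for $(R_*,C_*)=(D,D')$ and for $(R_*,C_*)=(D',D)$.

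For each $i$, each $d\ne0$ and each $\epsilon\in\{1,2\}$ define a structure as follows. It has a large component with sides $V_i\cup D$ and $V_{i+d}\cup D'$, using $\B_\epsilon'$. On every other pair $V_j,V_{j+d}$ it has a small component, using $\B_\epsilon$. In these $2n(n-1)$ structures, the layers of the kinds $\B$ and $\overline{\B'}$ belonging to a given pair form $2(n-2)$ quartets.

Ignore the terms \eqref{err} for a moment. Then a component covers a pair of vertices once if they lie on the same side, and $n-1$ times if they lie on opposite sides. Pairs inside one of the sets $V_j,D,D'$ are covered once by every structure. Pairs between $V_j$ and $V_{j'}$ are covered $n-1$ times by each of $2n$ structures. Pairs between $V_j$ and $D$, or $V_j$ and $D'$, are covered $1+(n-1)$ times for each $d$ and $\epsilon$. In all these cases the total is $2n(n-1)$.

So the true multigraph is $2n(n-1)$ times the complete graph, plus an error coming from $D\times D'$ and from \eqref{err}. The error is an integer combination of complete bipartite graphs between distinct members of a collection of $n+2$ disjoint sets of size $\delta$, namely $D$, $D'$ and one segment of each $V_j$. Counting edges shows that its coefficients add up to zero.

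Enlarge the collection to $4n$ disjoint sets of size $\delta$. Let the affine group of the field $\F_{4n}$ permute these sets, fixing all other vertices. It is doubly transitive of order $4n(4n-1)$. The errors therefore cancel when we take all images of our structures.
\end{proof}

Putting the three sections together, we arrive at our main result.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that a skew Hadamard matrix of order $2^cq$ exists for every positive integer $q$.
\end{theorem}
\begin{proof}
Let $N=2^{c_1}q$, where the constant $c_1\ge24\sigma+3$ is so large that the preceding results hold for all $N\ge2^{c_1}$. We have $k_4=2^7\cdot45$ and $k_8=2^9\cdot217$. As $45$ and $217$ are coprime, some fixed power of two $k$ is a nonnegative integer combination of $k_4$ and $k_8$. Repeating the two lists of Lemma \ref{cover} accordingly, we obtain $k$ structures on $V$ whose layers cover every pair exactly $k$ times. They provide $2k$ balanced families of weight $N-1$ with $O(1)$ blocks. We verify the hypotheses of Proposition \ref{multi}.

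Let the types be the classes of the partition generated by the sides of all components and by the sets $X,X',R_1,C_1,R_*,C_*$ of all quartets. There are $O(1)$ types. We first colour the \emph{layers} with $k$ colours.

For equal types, colour each layer by its structure. Two vertices of the same type lie on the same side of a component in every structure. So exactly one layer of each structure joins them.

Let $\alpha\ne\beta$, and restrict all layers to the pairs between $\alpha$ and $\beta$. A layer outside the quartets becomes complete or empty. A quartet becomes empty unless these pairs run between its rows and columns, and then they all fall under one case of Lemma \ref{quartet}. In cases a) and d) the quartet consists of two complementary pairs of graphs. In case b) it consists of a complementary pair and two complete graphs, and in case c) of a complementary pair and two empty graphs. Thus, after setting aside some empty ones, the layers can be grouped into classes, each of which partitions the pairs between $\alpha$ and $\beta$. Every pair is covered $k$ times, so there are exactly $k$ classes. These are our colours, and the layers set aside are coloured arbitrarily.

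Finally, colour a block by the colour of its layer together with the number, $1$ or $2$, of its group in Proposition \ref{comp}. This gives the required colourings with $2k$ colours. Hence there is a skew Hadamard matrix of order $2^tN$ with $t\le c_2$, where $c_2$ is absolute. If $S$ is a skew conference matrix, then so is $I\otimes\sR+S\otimes(\sP+\sQ)$, of twice the order. Thus $c=c_1+c_2$ works for every $q$.
\end{proof}

This proves Seberry's conjecture. It also shows that the orders of skew Hadamard matrices have positive lower density.

\section{The existence of doubly regular tournaments}

A tournament on $4j+3$ vertices is \emph{doubly regular} if every vertex dominates exactly $2j+1$ others, and any two vertices jointly dominate exactly $j$ others. Reid and Brown \cite{RB} proved that such a tournament exists if and only if there is a skew Hadamard matrix of order $4j+4$. Taking $c\ge2$ in Theorem \ref{main}, we get the following

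\begin{corollary}
There is a doubly regular tournament on $v$ vertices for every positive integer $v\equiv-1\pmod{2^c}$.
\end{corollary}

We end with a comment on the constant. We have not computed $c$, and the value given by our proof is enormous, so the theorem does not replace explicit constructions for small $q$ such as those recorded in \cite{SS}. The full conjecture, that $c=2$ suffices, remains open. Proposition \ref{array} alone spends a power of $2$ which grows with the number of blocks. A small value of $c$ would therefore need both a more economical array and a solution of \eqref{bal} with far fewer blocks.

\end{document}
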